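\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{problem}{Problem}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Ob}{\overline\Omega}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[The Greene--Krantz conjecture in dimension two]{On the tangential holomorphic vector fields and the Greene--Krantz conjecture in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32M05; Secondary 32H40, 32M25, 32T25.}
\keywords{Holomorphic vector field, automorphism group, infinite type point.}

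\begin{abstract}
Let $\Omega$ be any bounded domain in $\CC^2$ with $C^\infty$ boundary and non-compact automorphism group. We prove that its boundary is of finite type everywhere and that $\Omega$ is biholomorphic to $\{|z_1|^2+|z_2|^{2k}<1\}$. Nothing is assumed about pseudoconvexity, analytic discs in the boundary, or boundary regularity of automorphisms.
\end{abstract}

\maketitle

\section{Introduction}

A holomorphic vector field $X$ on a domain $\Omega\subset\CC^n$ is called {\it complete} if the solutions of $\dot y=X(y)$ exist for all real time. Suppose that $\Omega=\{\rho<0\}$ is bounded with smooth boundary and that $X$ is smooth up to the boundary. Then $X$ is complete exactly when it is {\it tangent} to $\partial\Omega$, that is,
$$
\re X\rho=0\quad\text{on }\partial\Omega .
$$
The complete fields form the Lie algebra of the automorphism group $\Aut(\Omega)$, and they are the main tool for studying that group when it is non-compact.

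Non-compactness means that an orbit accumulates at the boundary. If it does so at a strongly pseudoconvex point, then $\Omega$ is the ball, by the Wong--Rosay theorem \cite{W,R}. In $\CC^2$, Bedford and Pinchuk showed that $\Omega$ is biholomorphic to a Thullen domain
$$
E_k=\{|z_1|^2+|z_2|^{2k}<1\},\qquad k=1,2,\dots,
$$
if the boundary is pseudoconvex of finite type \cite{BP1,BP2}, or if it is real analytic \cite{BP3}. Local versions are due to Berteloot \cite{Ber} and Verma \cite{V}. Finite type is a hypothesis, or a consequence of real analyticity, in each of these theorems. Greene and Krantz \cite{GK} conjectured that it is automatic at an orbit accumulation point. We take their question in its unrestricted form, as stated in \cite{IK}.

\begin{problem}
Let $\Omega\subset\CC^n$ be a bounded domain with $C^\infty$ boundary and non-compact automorphism group. Show that every boundary orbit accumulation point is of finite type, and determine $\Omega$.
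\end{problem}

We solve this problem for $n=2$.

\begin{theorem}\label{T0}
Let $\Omega\subset\CC^2$ be a bounded domain with $C^\infty$ boundary. If $\Aut(\Omega)$ is non-compact, then every point of $\partial\Omega$ is of finite type, and $\Omega$ is biholomorphic to $E_k$ for some positive integer $k$.
\end{theorem}

In particular, a smoothly bounded domain in $\CC^2$ that is not pseudoconvex has compact automorphism group.

Earlier results on the conjecture require additional structure. It is known for Reinhardt domains \cite{FIK}, in the presence of a CR contraction \cite{KY}, and for convex domains whose limit set meets two closed complex faces \cite{Z}. Krantz \cite{Kr} treats convex domains in $\CC^2$; see also \cite{L}. The starting point of this article is the work of Kim and Ninh \cite{KN}, continued in \cite{N}, on tangential vector fields vanishing at an infinite type point of a hypersurface germ. To pass from such results to the conjecture one must produce a vector field, prove that it is regular at the boundary, and remove the hypotheses on the germ. We carry out all three steps.

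Several ideas are borrowed. Vector fields are obtained by scaling, as in \cite{BP1,Fr}, and the analysis of a parabolic field by weights follows \cite{BP1,BP3}. The regularity proof uses the unitary action on the Bergman space, as in \cite{BL}, and the weights introduced by Kohn \cite{Kohn}. The last step uses Fatou coordinates at a parabolic fixed point (cf.\ \cite{Ha}).

\section{Main results of this paper}

Throughout, $\Omega\subset\CC^2$ is a bounded domain with $C^\infty$ boundary $M$ and defining function $\rho$. We put $\delta=-\rho$ and $G=\Aut(\Omega)$, and write $\fg$ for the space of complete holomorphic vector fields. A point $x\in M$ is of {\it finite type} \cite{D} if the order of contact of holomorphic curves with $M$ at $x$ is bounded. The points of finite type form an open set.

We use the following theorems of H.~Cartan \cite{Na}. The group $G$ is a Lie group acting properly on $\Omega$, with Lie algebra $\fg$. A locally uniform limit of automorphisms is either an automorphism or a map into $M$.

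\begin{theorem}\label{T1}
Every $X\in\fg$ extends smoothly to $\Ob$ and is tangent to $M$.
\end{theorem}

Call a holomorphic vector field $X$, smooth on $\Ob$, {\it dissipative} if $X\rho$ is real and nonpositive on $M$. Thus $iX$ is tangent to $M$, and $X$ never points outward. The dissipative fields form a closed convex cone $\cC\subset i\fg$. A zero $x\in\Ob$ of $X$ is called {\it degenerate} if $\dv X(x)=0$, where $\dv X$ is the trace of the complex Jacobian $dX$.

\begin{theorem}\label{T2}
If $G$ is non-compact, then some nonzero $X\in\cC$ has a degenerate zero.
\end{theorem}

\begin{theorem}\label{T3}
If a nonzero $X\in\cC$ has a degenerate zero, then this is its only zero, $M$ is of finite type at every point, and $\Omega$ is biholomorphic to some $E_k$.
\end{theorem}

Theorems \ref{T2} and \ref{T3} together give Theorem \ref{T0}.

\begin{remark}
We make no claim for $n\ge3$. Dimension two is used in an essential way from Lemma \ref{disc} onward. The classification must also look different there, since non-pseudoconvex examples exist \cite{FIK}.
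\end{remark}

\begin{remark}[Notation]
We write $\partial\rho(y)v=\sum\rho_{z_j}(y)v_j$ and $H_y=\ker\partial\rho(y)$. The complex Hessian of $\rho$ is $\cL(v,v')=\sum\rho_{z_j\bar z_k}v_j\bar v'_k$. Near $M$ we put $\mathbf n=\overline{\partial\rho}/|\partial\rho|^2$, so that $\partial\rho\,\mathbf n=1$. The symbol $A\approx B$ means that $A/B$ lies between two positive constants. For $g\in G$ the Cauchy estimates give
\begin{equation}\label{cauchy}
\|dg(y)\|\le\frac C{\delta(y)},\quad \|dg(y)^{-1}\|\le\frac C{\delta(gy)},\quad
|dg(y)^{-1}v|\le\frac{C|v|}{\sqrt{\delta(gy)}}\ \ (v\in H_{gy}).
\end{equation}
\end{remark}

\begin{example}\label{ex}
The following domain shows the main obstacle:
$$
D=\{(w,z):|z|<1,\ \re(we^{i|z|^2})>0\}.
$$
The map $(w,z)\mapsto(w/(w+1),z)$ carries it onto a bounded domain. The orbits of the automorphisms $(w,z)\mapsto(e^{-t}w,z)$ accumulate on the boundary disc $\{w=0,\ |z|<1\}$. Near this disc the boundary is real analytic, and its Levi form changes sign. So no local argument can exclude limit discs. We shall use the smoothness of $M$ at the edge of such a disc, where $D$ has a corner.
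\end{example}

\section{On the boundary regularity of complete vector fields}

\subsection{Technical lemmas}
The first lemma is a form of Bernstein's theorem on separate analyticity.

\begin{lemma}\label{cross}
Let $X\in\fg$ have flow $h_t$. Let $E\subset\Omega$, $y_0\in\Omega$ and $r,\theta>0$. Assume that
\begin{itemize}
\item[(i)] for $y\in E$, the orbit $t\mapsto h_t(y)$ extends to a holomorphic map from the disc $\{|t|<r\}$ into $\Omega$;
\item[(ii)] every plurisubharmonic $v\le0$ on $\Omega$ with $v\le-1$ on $E$ has $v(y_0)\le-\theta$.
\end{itemize}
Then $|X(y_0)|\le C/(r\theta)$, where $C$ depends only on $\Omega$.
\end{lemma}

\begin{proof}
For $y\in E$, the formula $h_{t+is}(y)=h_t(h_{is}(y))$ extends the orbit to a bounded holomorphic map on a strip of width $2r$. For $k\in\mathbb Z$, let $F_k(t,y)$ be the $t$-derivative of the Littlewood--Paley piece of $t\mapsto h_t(y)$ with frequencies of size $2^k$. It is holomorphic in $y$ and bounded by $C2^k$. On $E$, a shift of contour gives the bound $C2^ke^{-cr2^k}$. Applying (ii) to $\log|F_k|$, we get $|F_k(t,y_0)|\le C2^ke^{-c\theta r2^k}$ for all $t$. Now sum over $k$.
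\end{proof}

We recall some standard facts on boundary values (\cite[Ch.~VII]{BER}, \cite[Ch.~V]{BCH}). Let $F$ be holomorphic on $\Omega$ with $|F|\le A\delta^{-N}$, and let $\chi\in C^\infty(\Ob)$. The integrals of $F\chi$ over $\{\delta>\epsilon\}$ and over $\{\delta=\epsilon\}$ have limits as $\epsilon\to0$. These limits are continuous under locally uniform convergence of $F$ when $A$ and $N$ are fixed. The boundary value of $F$ is a CR distribution. Its wave front set lies in one ray of the characteristic line bundle, and that of $\bar F$ lies in the opposite ray.

\begin{lemma}\label{gain}
Let $X$ be a holomorphic vector field of polynomial growth, and let $\beta$ be a smooth $(1,0)$-form near $\Ob$. If the boundary value of $\beta(X)$ is smooth, then for $|\alpha|=k$,
$$
|\beta(\partial^\alpha X)|\le C_k\Big(1+\sum_{l<k}|\nabla^lX|+\delta|\nabla^kX|\Big).
$$
\end{lemma}

\begin{proof}
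Near a point of $M$, choose linear coordinates $(w,z)$ with $\partial_w$ transversal to $H$. Choose smooth extensions $\tilde\beta$ of $\beta|_M$ and $\tilde h$ of the boundary value of $\beta(X)$ whose $\bar w$-derivatives vanish to infinite order on $M$. Put $F=\tilde\beta(X)-\tilde h$.

On each line $z=\text{const}$, the function $F$ has polynomial growth and boundary value zero. Also $\partial_{\bar w}F$ is smooth and flat at the boundary, uniformly in $z$. By ellipticity of $\partial_{\bar w}$, the extension of $F$ by zero is smooth in $w$, with uniform bounds. Hence $F=O(\delta^N)$ for all $N$. The derivatives of $F$ have polynomial growth, so by interpolation they are bounded. Leibniz' rule and $\tilde\beta=\beta+O(\delta)$ finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Take a small fixed ball for $E$ in Lemma \ref{cross}. By Hopf's lemma we may take $\theta=c\delta(y_0)$. Thus $|X|\le C/\delta$.

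The operators $U_tF=(F\circ h_t)\det dh_t$ are unitary on the Bergman space. For a polynomial $F$ we have $\frac d{dt}U_tF=\dv((U_tF)X)=O(\delta^{-4})$, uniformly in $t$. So for polynomials $F_1,F_2$ we may differentiate the identity $\langle U_tF_1,F_2\rangle=\langle F_1,U_{-t}F_2\rangle$ at $t=0$. By the divergence theorem, the result says that the boundary distribution $\re X\rho$ annihilates $F_1\bar F_2/|\nabla\rho|$. These functions span a dense subspace of $C^\infty(M)$. Hence $\re X\rho=0$ on $M$.

The wave front set of $X\rho=-\overline{X\rho}$ now lies in two opposite rays, so $X\rho$ is smooth on $M$. Let $L=\rho_{z_2}\partial_{z_1}-\rho_{z_1}\partial_{z_2}$. Then $\cL(X,L)=\bar L(X\rho)$ is smooth on $M$ as well. Thus Lemma \ref{gain} applies to $\beta=\partial\rho$ and to $\beta=\cL(\cdot,L)$.

Fix $k$, and let $u=|\nabla^kX|$ be the Hilbert--Schmidt norm. Then $\log u$ is plurisubharmonic and $u\le C\delta^{-k-1}$. For a large constant $A$, consider
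$$
\Psi_\epsilon=\frac{\delta^{k+2}}{(\delta+\epsilon)^k}\,e^{A|y|^2}u ,\qquad\epsilon>0.
$$
This function vanishes at $M$, so it has a maximum point $y\in\Omega$. Suppose that the maxima are unbounded as $\epsilon\to0$. Then, along a sequence, $y\to M$ and $\delta^2u(y)\to\infty$. In the rest of the proof $C$ is independent of $A$ and $\epsilon$.

On the inner normal segment of length $1/A$ from $y$, maximality gives $u(y')\le Cu(y)(\delta(y)/\delta(y'))^2$. Integrating along this segment, we find for $l<k$ and small $\epsilon$ that
$$
|\nabla^lX(y)|\le C_A+C\delta u(y)\le 2C\delta u(y).
$$
Choose $\alpha$ with $|\alpha|=k$ so that $v=\partial^\alpha X(y)/u(y)$ has length at least $c_k>0$. By Lemma \ref{gain}, $|\partial\rho\,v|+|\cL(v,L)|\le C\delta$. Hence $|\cL(v,v)|\le C\delta$. The complex Hessians of $\log\delta$ and $\log(\delta+\epsilon)$ at $y$ in the direction $v$ are therefore bounded by $C$. That of $\log\Psi_\epsilon$ is then at least $Ac_k^2-C$, which is positive for large $A$. This is impossible at a maximum.

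So the maxima are bounded, and $|\nabla^kX|\le C_k\delta^{-2}$. Since $k$ is arbitrary, $X$ is smooth on $\Ob$. \hfill$\Box$

\subsection{On the dissipative fields}
As $\fg$ is finite dimensional, all $C^k(\Ob)$-norms on it are equivalent. We fix one norm $\|\cdot\|$ and use it on $i\fg$ too.

A field $X\in\cC$ has a flow $S^\zeta:\Ob\to\Ob$ for $\re\zeta\ge0$. It is holomorphic in $\zeta$, each $S^\zeta$ is smooth and injective and maps $\Omega$ into $\Omega$, and $S^{it}\in G$. Since the orbits are bounded,
\begin{equation}\label{speed}
|X(S^\zeta y)|\le C/\re\zeta .
\end{equation}
By Theorem \ref{T1}, $\cC$ consists of the fields in $i\fg$ whose forward orbits exist in $\Omega$ for all time. Hence $\cC$ is $G$-invariant. By Liouville's theorem it contains no line.

\begin{lemma}\label{basic}
Let $X\in\cC$ be nonzero.
\begin{itemize}
\item[(a)] At a zero $x\in M$ we have $d(X\rho)=0$. So $dX(x)$ maps $\CC^2$ into $H_x$, and it acts on $H_x$ by the scalar $\dv X(x)$.
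\item[(b)] For $y\in\Omega$ we have $\delta(S^sy)\ge e^{-o(s)}$ as $s\to+\infty$.
\item[(c)] Near a zero in $\Omega$, the field is linear and diagonal in suitable coordinates. Its eigenvalues are real, nonpositive and not both zero. If there is such a zero, every orbit $S^sy$ in $\Omega$ converges to a point of $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The function $X\rho|_M$ has a maximum at $x$, and $\bar{\mathbf n}(X\rho)=\cL(X,\mathbf n)$ vanishes there.

(b) By \eqref{speed} the orbit approaches the zero set. By (a) and the sign of $X\rho$ on $M$, we get $\frac d{ds}\delta=-2\re X\rho\ge-o(1)\delta$.

(c) The maps $S^{it}$ lie in the compact isotropy group of the zero, so they can be linearized. The eigenvalues are nonpositive because $S^s$ is bounded. Thus $X\circ S^s$ is exponentially small on a ball. By the two-constants theorem the same holds on every compact set. Every orbit therefore converges exponentially fast, and by (b) its limit is not on $M$.
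\end{proof}

\section{On the vector fields produced by an automorphism orbit}

\subsection{Technical lemmas}
Let $g_j\in G$ converge locally uniformly to a map $\phi:\Omega\to M$. We pass to subsequences freely.

\begin{lemma}\label{scale}
There are positive numbers $\lambda_j\to0$ such that $\Lambda_j=\lambda_j(dg_j)^{-1}$ converges locally uniformly to a holomorphic matrix $\Lambda\not\equiv0$. It satisfies $d\phi\,\Lambda=0$ and $\Lambda(y)H_{\phi(y)}=0$. On compact sets,
\begin{equation}\label{depth}
c\lambda_j\le\delta\circ g_j\le C\lambda_j/\|\Lambda_j\| .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\lambda_j$ so that $\sup\|\Lambda_j\|=1$ on a fixed ball. The set of points near which $\Lambda_j$ is bounded is open and nonempty. We show that it is closed.

Let $y$ be in its closure, and let $\re\partial\rho(\phi(y))\nu<0$. On a small ball $B$ about $y$, the maps $T_j^s=g_j^{-1}(g_j+s\lambda_j\nu)$ are defined and bounded for small $s\ge0$. They form the flow of $Y_j=\Lambda_j\nu$. Since $Y_j$ is bounded on some ball inside $B$, we have $|T_j^s-\mathrm{id}|\le Cs$ on a smaller ball. By the two-constants theorem, $\|dT_j^s-I\|\le Cs^\theta$ on $\frac12B$ for some $\theta>0$. Now
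$$
T_j^s-\mathrm{id}=\Big(\int_0^s dT_j^{s'}\,ds'\Big)Y_j .
$$
Taking a fixed small $s$, we see that $Y_j$ is bounded on $\frac12B$. The vectors $\nu$ in question span $\CC^2$, so $\Lambda_j$ is bounded near $y$.

Thus we may assume that $\Lambda_j\to\Lambda\not\equiv0$. The shortest segment from $g_jy$ to $M$ pulls back to a path that leaves a fixed ball about $y$. This gives the first inequality in \eqref{depth}, and so $\lambda_j\to0$. The remaining assertions follow from \eqref{cauchy} and $dg_j\Lambda_j=\lambda_jI$.
\end{proof}

\begin{lemma}\label{leaf}
Let $y\in\Omega$ and $\partial\rho(\phi(y))\nu=-1$. Suppose that $r>0$ and $\delta\circ g_j\ge2r\lambda_j$ near $y$ for large $j$. Then
$$
y(\zeta)=\lim g_j^{-1}(g_jy+\zeta\lambda_j\nu),\qquad\re\zeta>-r,
$$
is an integral curve of $\Lambda\nu$ in $\Omega$, and $\phi$ is constant on it. In particular, if $\phi$ is constant, then $\Lambda\nu$ is a nonzero element of $\cC$.
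\end{lemma}

\begin{proof}
Let $D$ be a relatively compact domain in the half-plane, with $0\in D$. The maps $(y',\zeta)\mapsto g_j^{-1}(g_jy'+\zeta\lambda_j\nu)$ are defined and bounded on $U\times D$, for a neighborhood $U$ of $y$ and large $j$. They converge to the flow of $\Lambda\nu$ near $\zeta=0$, hence they converge everywhere. By Hurwitz's theorem the Jacobian of the limit in $y'$ has no zeros. So the limit takes values in the interior of $\Ob$, which is $\Omega$. Finally, $g_jy+\zeta\lambda_j\nu\to\phi(y)$.
\end{proof}

The next lemma produces a complete field from a limit disc, whatever the behavior of the Levi form near that disc.

\begin{lemma}\label{disc}
If $\phi$ is nonconstant, then $d\phi$ has rank one everywhere. Moreover there is a holomorphic vector field $X\not\equiv0$ with $d\phi\,X=0$ such that one of the following holds.
\begin{itemize}
\item[(i)] $X\in\cC$.
\item[(ii)] $X\in\fg$, each orbit of its flow $h_t$ extends to a holomorphic map from a horizontal strip of width $\pi$ into $\Omega$, and $\delta(g_jh_ty)/\delta(g_jy)\to e^{-t}$.
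\end{itemize}
\end{lemma}

\begin{proof}
We have $\Lambda_j=f_j\operatorname{adj}(dg_j)$, where $f_j=\lambda_j/\det dg_j$. The functions $f_j$ converge off the analytic set $\{d\phi=0\}$, hence on $\Omega$. Their limit $f$ has no zeros, by Hurwitz's theorem. So $\Lambda=f\operatorname{adj}(d\phi)$.

Suppose that $d\phi(y)=0$, and let $\nu$ be as in Lemma \ref{leaf}. The field $Y=\Lambda\nu$ vanishes at $y$. It preserves the form $f^{-1}dz_1\wedge dz_2$, so $dY(y)$ has trace zero. As in Lemma \ref{leaf}, the flow of $Y$ is bounded on a fixed neighborhood of $y$ for all times $\zeta$ with $|\arg\zeta|\le\pi/4$. Hence $dY(y)=0$. If $Y\not\equiv0$, its lowest order Taylor term at $y$ would make a Taylor coefficient of the flow grow linearly. So $Y\equiv0$, and then $\Lambda\equiv0$, which is false. Thus $d\phi$ has rank one, $\Lambda$ has no zeros, and $\delta\circ g_j\approx\lambda_j$ on compact sets.

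Each point of $\Omega$ now has a neighborhood $U$ which $\phi$ maps onto a smooth complex curve $V=\{W=0\}\subset M$, with $dW\neq0$. Near $V$ we have $\rho=\re(\beta W)+O(|W|^2)$, where $\beta$ is smooth and nonzero. Put $W_j=W\circ g_j$. Shrinking $U$, we get a constant $\beta_0\ne0$ with
$$
|\re(\beta_0W_j)|\le C\lambda_j+\tfrac12|\beta_0W_j|\quad\text{on }U.
$$
So $3C\lambda_j-\beta_0W_j$ omits the negative real axis. Apply Harnack's inequality to its square root. It shows that the values of $\lambda_j+|W_j|$ at different points of a compact subset of $U$ are comparable. Two choices of $W$ differ by a nonvanishing holomorphic factor, and $\Omega$ is connected. Hence, if $m_j$ is the value of $\lambda_j+|W_j|$ at one base point, we may assume that
$$
W_j/m_j\to w\ \text{ in every chart},\qquad \lambda_j/m_j\to\lambda\in[0,1].
$$
If $\lambda=0$, then $w\not\equiv0$.

Locally choose a holomorphic map $\xi:U\to\CC^2$ with $dW(\phi)\xi=w$. It is well defined modulo $H_\phi$, independently of $W$. Therefore
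$$
X=\Lambda\xi,\qquad \chi=-\partial\rho(\phi)\xi=-\tfrac12\beta(\phi)w
$$
are globally defined, and $X$ is holomorphic. We have $\delta\circ g_j/m_j\to2\re\chi$. Along a curve $y(\zeta)$ from Lemma \ref{leaf}, the definitions give
$$
X(y(\zeta))=\chi(y(\zeta))\,y'(\zeta),\qquad \chi(y(\zeta))=\chi(y)+\lambda\zeta .
$$

If $\lambda=0$, then $\chi$ is purely imaginary and constant on these curves. Its zero set is a proper analytic subset, so $\im\chi$ does not change sign. Hence $iX$ or $-iX$ is dissipative, which gives (i).

If $\lambda>0$, then $\re\chi>0$. By Lemma \ref{leaf} each curve is defined on the whole half-plane $\re\chi>0$. The field $-X/\lambda$ acts on it by $\chi\mapsto e^{-t}\chi$. This gives (ii).
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Assume that $G$ is non-compact and that no nonzero $X\in\cC$ has a degenerate zero. By compactness,
\begin{equation}\label{nondeg}
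|\dv X(x)|\ge c\|X\|\quad\text{whenever }X\in\cC,\ X(x)=0 .
\end{equation}
We reach a contradiction in five steps.

\medskip\noindent{\bf Step 1.} {\it We have $\|g_*X\|\approx\|X\|$, uniformly for $g\in G$ and $X\in\cC$.}

Fix $X\ne0$ and $y\in\Omega$. By \eqref{cauchy} and Lemma \ref{basic}(b), $\log|\det dS^{it}(S^sy)|\le o(s)$, uniformly in $t$. By \eqref{speed}, $\dv X(S^{s+it}y)$ varies by $O(\epsilon)$ for $|t|\le\epsilon s$. Taking $t=\pm\epsilon s$, we see that $\im\dv X(S^sy)\to0$. Now use \eqref{nondeg} and the boundedness of $\det dS^s(y)$. For large $s$ they give
\begin{equation}\label{rate}
-\re\dv X(S^sy)\approx\|X\|,\qquad -s^{-1}\log|\det dS^s(y)|\approx\|X\| ,
\end{equation}
with constants independent of $X$. Conjugation by $g$ changes $\log|\det dS^s|$ by $o(s)$, by \eqref{cauchy} and Lemma \ref{basic}(b) applied to $X$ and to $g_*X$. This proves the claim.

\medskip\noindent{\bf Step 2.} {\it Every limit map $\phi:\Omega\to M$ is constant.}

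Otherwise take $X$ from Lemma \ref{disc}, and put $X_j=g_{j*}X$. Then $X_j\circ g_j=dg_jX\to0$. Note that if a dissipative field vanishes on a curve $V\subset M$, then these zeros are degenerate, by Lemma \ref{basic}(a).

In case (i), Step 1 shows that $X_j$ subconverges to a nonzero element of $\cC$ vanishing on $\phi(\Omega)$. This is a contradiction.

In case (ii), write $2\re Z\rho=n_Z\rho$ for $Z\in\fg$. The function $n_Z$ is smooth on $\Ob$. At a zero on $M$ it is the eigenvalue of $dZ$ on $\CC^2/H$. By (ii),
\begin{equation}\label{normal}
\int_0^1n_{X_j}(g_jh_ty)\,dt\to-1 .
\end{equation}
So $c_j=\|X_j\|$ is bounded away from zero.

Suppose that $c_j\to\infty$. Then $Z=\lim X_j/c_j$ is nonzero and vanishes on $\phi(\Omega)$. The orbits of $X_j/c_j$ extend to strips of width $\pi c_j$. So $\Omega=A_+\cup A_-$, where $A_\pm$ is the closed set of points whose forward orbit under $\pm iZ$ stays in $\Ob$. By Liouville's theorem, $A_+\cap A_-$ lies in the zero set of $Z$. That set does not disconnect $\Omega$, so $A_+$ or $A_-$ is all of $\Omega$. Then $iZ$ or $-iZ$ is dissipative and vanishes on a curve in $M$, a contradiction.

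We may therefore assume that $X_j\to Z\in\fg$. Then $Z=0$ on $\phi(\Omega)$, and $n_Z=-1$ there by \eqref{normal}. Let $\Phi$ be a limit of the flow of $Z$ along a sequence of times tending to $+\infty$. Near a curve $V=\{W=0\}\subset\phi(\Omega)$ we have $ZW=-W+O(|W|^2)$ and $Z=O(|W|)$. So orbits starting close to $V$ converge to nearby points of $V$. Hence $\Phi$ is a nonconstant map into $M$, and by the identity theorem $Z\circ\Phi=0$ and $\dv Z\circ\Phi=-1$ on $\Omega$.

Wherever $d\Phi\neq0$, the matrix $dZ(\Phi)$ annihilates $H_\Phi$. By continuity, at every point of $\overline{\Phi(\Omega)}$ the field $Z$ vanishes, with eigenvalue $0$ on $H$ and eigenvalue $-1$ on a line transversal to $H$. Let $p$ be a point of $\overline{\Phi(\Omega)}$ farthest from the origin. The stable manifold of $p$, for any smooth extension of $Z$, is tangent to that line. It therefore contains a point $y\in\Omega$. Then $\Phi(y)=p$, and $\Phi$ is constant by the maximum principle. This contradiction completes Step 2.

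\medskip
By Lemma \ref{leaf}, each sequence $g_j$ diverging in $G$ now yields a nonzero field $Y=\lim Y_j\in\cC$, where $Y_j=\Lambda_j\nu$. Put $\ell_j=\log\det dg_j$. Since $g_{j*}Y_j$ is a constant field,
\begin{equation}\label{div}
\dv Y_j+Y_j\ell_j=0 .
\end{equation}

\medskip\noindent{\bf Step 3.} {\it There is no $y\in\Omega$ at which $d\ell_j(y)$ is bounded.}

Let $p$ be the value of $\phi$. By Step 1, $g_{j*}Y$ subconverges to a nonzero $Z\in\cC$. We have $Z(p)=\lim dg_j(y)Y(y)=0$. If $d\ell_j(y)$ were bounded, \eqref{div} would give
$$
\dv Z(p)=\lim(\dv Y+Y\ell_j)(y)=\lim\big(\dv(Y-Y_j)+(Y-Y_j)\ell_j\big)(y)=0 .
$$

\medskip\noindent{\bf Step 4.} {\it Every nonzero $X\in\cC$ has a zero in $\Omega$.}

Suppose not. By \eqref{speed}, $X$ has a zero on $M$. If $\{S^{it}\}$ were relatively compact in $G$, its closure would be a torus. By Theorem \ref{T1} this torus would act smoothly on $\Ob$. It would fix that zero, hence also the inner normal geodesic of an invariant metric, giving zeros in $\Omega$. So some sequence $S^{it_j}$ diverges in $G$.

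Fix $y\in\Omega$. By Lemma \ref{basic}(a) and \eqref{rate}, one eigenvalue of $dX(S^sy)$ tends to $0$ and the other has real part at most $-c$. The $s$-derivative of this matrix tends to $0$. In a frame of eigenvectors the variational equation reads
$$
\dot v_1=o(1)|v|,\qquad\dot v_2=\mu(s)v_2+o(1)|v|,\qquad\re\mu\le-c .
$$
For large $s$ the cone $|v_1|\le|v_2|$ is backward invariant, so some nonzero solution stays in it. Hence there is $v\neq0$ such that $dS^s(y)v$ decays exponentially. By Lemma \ref{basic}(b), $v$ is not a multiple of $X(y)$.

The function $dS^\zeta(y)v$ is bounded for $\re\zeta\ge0$. By the Phragm\'en--Lindel\"of principle it is $O(e^{-c'\re\zeta})$. For $\ell^\zeta=\log\det dS^\zeta$ we have
$$
d\ell^{it}(y)v=\int_0^{it}d(\dv X)\big(dS^\zeta(y)v\big)\,d\zeta,\qquad
d\ell^{it}(y)X(y)=\dv X(S^{it}y)-\dv X(y).
$$
The integral is bounded, as we see by moving the contour to two horizontal rays. So $d\ell^{it}(y)$ is bounded, contrary to Step 3.

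\medskip\noindent{\bf Step 5.} {\it Conclusion.}

By Step 1, $G$ acts on the span of $\cC$ through a relatively compact group. Averaging gives a nonzero $G$-invariant $X\in\cC$. By Step 4 it has a zero in $\Omega$. If both eigenvalues there were negative, all orbits would converge to this zero. It would then be fixed by $G$, and $G$ would be compact. So the eigenvalues are $0$ and $-\mu<0$, and $S^{it}$ is a smooth circle action on $\Ob$.

The fixed set of this action is a compact bordered Riemann surface transversal to $M$. A subgroup of finite index in $G$ preserves a component $F$ of its interior and has unbounded orbits in $F$. Hence $F$ is a disc, and the subgroup contains an element $g$ that is parabolic or hyperbolic on $F$. Replacing $g$ by $g^{-1}$ if necessary, we identify $F$ with $\{\re\eta>0\}$ so that $g(\eta)=\eta+i$, or $g(\eta)=\kappa\eta$ with $0<\kappa<1$. On $F$ we have $\delta\approx\re\eta/|1+\eta|^2$.

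Apply the construction above to the iterates $g^n$, which converge to a point $p$ of the boundary of $F$. Take $\nu$ tangent to $\overline F$ at $p$, with $\partial\rho(p)\nu=-1$. At $g^ny$, for $y\in F$, split $\nu$ into eigenvectors of $dX$. The component with eigenvalue $-\mu$ tends to zero. Pulling back, we get, locally uniformly on $F$,
$$
Y_n=\epsilon_n(1+o(1))\,\partial_\eta+Y_n'',\qquad\epsilon_n>0,
$$
where $Y_n''\to0$ and $Y_n''$ lies in the $(-\mu)$-eigenspace. By Step 4 and Lemma \ref{basic}(c), the orbits of the limit field $Y$ converge in $\Omega$. So $Y|_F$ is not a positive multiple of $\partial_\eta$, and $\epsilon_n\to0$. Thus $Y=0$ on $F$. By Lemma \ref{basic}(c), $\dv Y$ is real and negative on $F$, hence constant.

Invariance of $X$ gives $\dv X\circ g^n=\dv X+X\ell_n$. Differentiating at a point of $F$, we see that $d\ell_n$ is locally bounded on the $(-\mu)$-eigenspaces. So \eqref{div} yields
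$$
\partial_\eta\ell_n=A_n(1+o(1)),\qquad A_n=|\partial_\eta\ell_n(1)|\to\infty,
$$
locally uniformly on $F$. This holds along the full sequence, because every subsequence has a further subsequence along which it holds. Choose the branches $\ell_n=\sum_{m<n}\ell_1\circ g^m$ on $F$. Then
\begin{equation}\label{growth}
\ell_{n+1}(1)-\ell_n(1)=\ell_n(g(1))-\ell_n(1)+\ell_1(1)=A_n\big(g(1)-1+o(1)\big).
\end{equation}

In the hyperbolic case \eqref{growth} gives $|\re\ell_n(1)|/n\to\infty$, whereas \eqref{cauchy} gives $\re\ell_n(1)=O(n)$.

In the parabolic case \eqref{growth} gives $|\ell_n(1)|/n\to\infty$. By \eqref{cauchy}, $|\re\ell_n|\le C\log n$ where $\re\eta\ge\frac12$ and $|\eta|\le4n$. Hence $|\partial_\eta\ell_n|\le C\log n/\re\eta$ on the polygonal path through $1$, $n$, $n+in$, $1+in$. Integrating, we obtain
$$
\ell_{2n}(1)=\ell_n(1)+\ell_n(1+in)=2\ell_n(1)+O(\log^2n).
$$
So $2^{-m}\ell_{2^m}(1)$ is bounded. Both cases are impossible, and Theorem \ref{T2} is proved. \hfill$\Box$

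\section{Analysis of holomorphic tangent vector fields}

In this section $X\in\cC$ is nonzero and has a degenerate zero. By Lemma \ref{basic}, its degenerate zeros lie on $M$, and $dX$ is nilpotent at each of them. Let $N_\infty$ be the compact, possibly empty, set of degenerate zeros of infinite type.

At a degenerate zero $x$ we use {\it normal coordinates} \cite[Ch.~IV]{BER}. These are formal holomorphic coordinates $(w,z)$ in which $\Omega$ is given by
$$
\re w>\varphi(z,\bar z,t),\qquad t=\im w,
$$
with $\varphi$ divisible by $z\bar z$. For estimates we use holomorphic coordinates that agree with them to a sufficiently high order. The type $l$ of $x$ is the vanishing order of $\varphi(z,\bar z,0)$; cf.\ \cite[Theorem 2]{KN}.

Write $X=X_1\partial_w+X_2\partial_z$ and take $\rho=2\varphi-2\re w$. Then
$$
X\rho=-X_1(1+i\varphi_t)+2X_2\varphi_z ,
$$
and this is real on $M$. Setting $\bar z=0$ in the reality condition gives the formal identity
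\begin{equation}\label{real}
X_1(it,z)=\overline{X}_1(-it,0)-2\overline{X}_2(-it,0)\,\varphi_{\bar z}(z,0,t).
\end{equation}

If $l=\infty$, then for every $\sigma>0$ we may choose the coordinates so that the discs $\{w=\epsilon w_0,\ |z|<\epsilon^\sigma\}$ lie in $\Omega$, for fixed $w_0$ with $\re w_0>0$ and small $\epsilon$. Consequently
\begin{equation}\label{flat}
|\partial_z^mS^\zeta|\le C\epsilon^{-m\sigma}
\end{equation}
near the centers of these discs, uniformly in $\zeta$. We write $O(3)$ for terms vanishing to third order at $x$.

\subsection{Technical lemmas}

\begin{lemma}\label{nonflat}
The field $X$ is not of the form $\gamma w^2\partial_z+O(3)$ with $\gamma\in\CC$.
\end{lemma}

\begin{proof}
Suppose it is, and let $E$ be the ball of radius $\epsilon/4$ about $(\epsilon,0)$. Where $|w|\le2\epsilon$ and $|z|\le C\epsilon^{0.9}$, we have $X_2=O(\epsilon^2)$ and $X_1=O(\epsilon^{2.7})$. So the orbits from $E$ stay in $\Omega$ for all complex times $|\zeta|<\epsilon^{-1.1}$.

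Let $y_0$ range over a fixed small ball centered on the inner normal at $x$. In the complex line through $x$ and $y_0$, the set $E$ has harmonic measure at least $c\epsilon$ at $y_0$. Lemma \ref{cross}, applied to $iX$, gives $|X(y_0)|\le C\epsilon^{0.1}$. Hence $X\equiv0$, a contradiction.
\end{proof}

Extend $X$ smoothly across $M$. Then $\bar\partial X$ vanishes to infinite order on $\Ob$. Let $b=\partial_\nu X$ be the complex derivative of $X$ along the constant vector $\nu=\mathbf n(x)$.

\begin{lemma}\label{divisible}
Near $x$ we have
\begin{equation}\label{b}
|b\rho|\le C\big(\sqrt{|X|}+|\rho|\big).
\end{equation}
If $x\in N_\infty$, then $X_2$ is formally divisible by $w$, and $X_1$ is formally divisible by $w^2$.
\end{lemma}

\begin{proof}
Let $F=X\rho$. Since $F\le0$ on $M$, its tangential gradient is $O(\sqrt{|F|})$. Also $\bar{\mathbf n}F=O(|X|)$ on $M$. So $|dF|\le C(\sqrt{|F|}+|X|)$ on $M$. If $y'\in M$ is the point nearest to $y$, then
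$$
|F(y')|\le|F(y)|+C|\rho(y)|\big(\sqrt{|F(y')|}+|X(y)|+|\rho(y)|\big).
$$
Thus $|F(y')|\le C(|X(y)|+\rho(y)^2)$, and $|dF|\le C(\sqrt{|X|}+|\rho|)$ near $M$. Since $b\rho=\partial_\nu F+O(|X|)$, we get \eqref{b}.

Let $x\in N_\infty$. By \eqref{real}, $X_1(0,z)=0$ formally. Suppose that $X_2(0,z)=\gamma z^m+\cdots$ with $\gamma\ne0$. Then $m\ge2$, and
$$
S^s(0,z)=(0,z+\gamma sz^m)+O(|z|^{m+1}).
$$
Since $dX(x)^2=0$, the linear flow at $x$ and its inverse are $O(s)$ for $s\ge1$. We apply variation of constants successively to $S^s$ and its derivatives. This gives $K=K(m)$ such that, for $s\le\epsilon^{-1/(K+4)}$, the orbits starting within $\epsilon$ of $x$ stay within $Cs\epsilon$ of $x$, and the derivatives of $S^s$ of order at most $m+1$ are $O(s^K)$ there. Hence
$$
\partial_z^mS^s(\epsilon,0)=(0,m!\,\gamma s)+O(\epsilon s^K).
$$
For $s=\epsilon^{-1/(K+4)}$ and small $\sigma$, this contradicts \eqref{flat}.

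So $X$ vanishes on the formal curve $\{w=0\}$. By \eqref{b}, $b$ is tangent to this curve. That is, $\partial_wX_1(0,z)=0$.
\end{proof}

\begin{lemma}\label{second}
At each $x\in N_\infty$ there are $c>0$ and $a,\gamma\in\CC$ such that
\begin{equation}\label{quad}
X=-cw^2\partial_w-w(az-\gamma w)\partial_z+O(3).
\end{equation}
\end{lemma}

\begin{proof}
We first show that $dX=0$ on $N_\infty$. For $x\in N_\infty$ and small $\tau\in\CC$, let $f(\tau)$ be the time-one image of $x$ under the flow of $\tau b$. Put $F=X\circ f$ and $m(r)=\max_{|\tau|\le r}|F|$. By Lemma \ref{divisible}, $X$ vanishes on a formal curve to which $b$ is tangent. So $F$ vanishes to infinite order at $0$.

Gronwall's inequality and \eqref{b} give $|\rho(f(\tau))|\le C\sqrt{m(|\tau|)}$. Since $\bar\partial b$ and $\bar\partial X$ are $O(\rho^2)$, the variational equation then gives
\begin{equation}\label{dbar}
|\partial_{\bar\tau}f|+|\partial_{\bar\tau}F|\le Cm(|\tau|).
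\end{equation}
We now use Carleman's argument. Let $m_k$ be the maximum of $|F/\tau^k|$ on $|\tau|\le r$. By \eqref{dbar}, $|\partial_{\bar\tau}(F/\tau^k)|\le Cm_k$. The Cauchy--Pompeiu formula yields $m_k\le r^{-k}m(r)+Crm_k$, with $C$ independent of $k$. For small $r$ we obtain $|F(\tau)|\le2(|\tau|/r)^km(r)$ for all $k$. So $F\equiv0$, and $f$ is a holomorphic disc of zeros of $X$ in $M$, with $f'(0)=b(x)$.

Suppose that $dX\not\equiv0$ on $N_\infty$, and let $x$ maximize $\log\|dX(y)\|+|y|^2$ on $N_\infty$. Since $dX(x)H_x=0$, we have $b(x)\neq0$. The disc $f$ is then nonconstant, so it lies in $N_\infty$. The function being maximized is strictly subharmonic along $f$, a contradiction.

Thus $dX=0$ on $N_\infty$, and Lemma \ref{divisible} gives \eqref{quad} for some $c\in\CC$. As $X\rho=-ct^2+O(3)$ on $M$, we have $c\ge0$.

Suppose that $c=0$. Then $a\ne0$, by Lemma \ref{nonflat}. Choose $w_0$ and $\zeta_0$ in the open right half-plane with $\re(aw_0\zeta_0)<0$. Rescale the coordinates by $\epsilon$ and the time by $1/\epsilon$. On bounded sets the rescaled field is within $O(\epsilon)$, in $C^1$, of $-w(az-\gamma w)\partial_z$. The latter field vanishes at $(w_0,\gamma w_0/a)$, and its flow in the direction $\zeta_0$ expands $\partial_z$ exponentially there. By Gronwall's inequality the approximation is valid for rescaled times up to $c_1\log(1/\epsilon)$, for a small fixed $c_1$. So $|\partial_zS^\zeta|$ reaches $\epsilon^{-c_2}$, where $c_2>0$ is independent of $\sigma$. This contradicts \eqref{flat}.
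\end{proof}

In the finite type case we use the known symmetries of the models $\{\re w=P(z,\bar z)\}$, where $P\neq0$ is homogeneous of degree $l$ and has no harmonic terms \cite{Kol}. For $l\ge3$, the local automorphisms fixing $0$ are linear and diagonal, unless $l=2k$ and $P=c|z|^{2k}$. In that case they are generated by the diagonal ones and the flow of $iX_0$, where
$$
X_0=-w^2\partial_w-\tfrac1kwz\,\partial_z .
$$

\begin{lemma}\label{form}
After multiplying $X$ by a positive constant, there are a degenerate zero $p$ and a number $a$ with $\alpha=\re a>0$ such that the following hold at $p$. Give $w$ the weight $1$ and $z$ the weight $\theta=\min(\alpha,\frac12)$.
\begin{itemize}
\item[(a)] Either $l=\infty$, or $l=2k$, $a=1/k$ and $\varphi(z,\bar z,0)=c|z|^{2k}+O(|z|^{2k+1})$ with $c\ne0$.
\item[(b)] The terms of $X_1+w^2$ have weight $>2$, and those of $X_2+awz$ have weight $>1+\theta$.
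\item[(c)] If $l\ne2$, there is $\kappa\in i\RR$ such that the terms of $X_1+w^2+\kappa w^3$ have weight $>3$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Case 1.} $N_\infty=\emptyset$. Let $p$ be any degenerate zero. For the moment give $z$ the weight $1/l$. By Lemma \ref{nonflat}, $X$ has a nonzero part of lowest weight, and this part is dissipative for the model. Its weight is positive, because $X(p)=0$ and $dX(p)$ is nilpotent.

If $l\ge3$, the classification just recalled shows that $l=2k$ and that this part is a positive multiple of $X_0$. If $l=2$, the Lie algebra $\mathfrak{su}(2,1)$ also has elements of weight $\frac12$. Their normal components are nonzero and odd in $z$, so they are not dissipative, and the conclusion is the same. This gives (a). It also gives (b), since $\theta\ge1/l$ and the only terms of $X_2$ independent of $z$ are $w^j$ with $j\ge2$.

\smallskip
{\bf Case 2.} $N_\infty\ne\emptyset$. Let $p$ be a point of $N_\infty$ farthest from the origin, and normalize $c=1$ in \eqref{quad}. Once we know that $\alpha>0$, (b) follows from Lemma \ref{divisible}.

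Suppose that $\alpha\le0$. A linear change $z\mapsto z+\text{const}\cdot w$ makes $\gamma=0$. With $\xi=z/w$, the integral curves over the interval $0<w\le\epsilon$ satisfy
$$
w\,\frac{d\xi}{dw}=(a-1)\xi+O(w)\qquad(|\xi|\le1).
$$
The solution with $\xi(w_1)=0$ satisfies $|\xi|\le Cw$ for $w\ge w_1$. Letting $w_1\to0$, we get an integral curve $z=O(w^2)$ in $\Omega$ that ends at $p$. It has the form $S^{\zeta(w)}y$, where $\re\zeta(w)\to\infty$ as $w\to0$. Along it, $|\det dS^\zeta(y)|\approx w^{2+\alpha}$ and $|dS^\zeta(y)X(y)|\approx w^2$. Hence $\|dS^\zeta(y)\|$ is bounded below.

So a limit $\Phi$ of the maps $S^{\zeta(w)}$ is nonconstant, with $\Phi(y)=p$ and $X\circ\Phi=0$. If $\Phi$ took a value in $\Omega$, then by Lemma \ref{basic}(c) the holomorphic function $\dv X\circ\Phi$ would be a negative constant. But it vanishes at $y$. So $\Phi(\Omega)\subset M$, and therefore $\Phi(\Omega)\subset N_\infty$. This contradicts the maximum principle.

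\smallskip
It remains to prove (c). In both cases $X_2(w,0)=O(w^2)$. For $l\ne2$ we have $\varphi_{\bar z}(z,0,0)=O(z^l)$. So \eqref{real} shows that $X_1$ has no term $w^2z^j$ with $0<j<l$, and that $X_1(it,0)$ is real. The terms $z^j$ and $wz^j$ are absent if $l=\infty$. If $l=2k$, they occur only with $j>4k$ and $j>2k$ respectively, so they have weight $>3$.
\end{proof}

\subsection{Holomorphic tangent vector fields: Proof of Theorem \ref{T3}}
We work at the point $p$ of Lemma \ref{form}. A prime denotes $d/d\zeta$ along orbits, and $\sigma>0$ is small. Fix $R$, and consider the part of $\Ob$ where $|z|\le R|w|^\theta$ and $|w|$ is small. There, as long as $\arg w$ stays bounded,
\begin{equation}\label{ode}
\begin{gathered}
(\log w)'=-w+O(|w|^{1+\sigma}),\qquad (zw^{-a})'=O(|w|^{1+\theta-\alpha+\sigma}),\\
\dv X=-(2+a)w+O(|w|^{1+\sigma}).
\end{gathered}
\end{equation}
In particular $(1/w)'=1+O(|w|^\sigma)$. If $l\ne2$, we also have
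\begin{equation}\label{omega}
\omega'=1+O(|w|^{1+\sigma}),\qquad\text{where }\omega=1/w+\kappa\log w .
\end{equation}

\medskip\noindent{\bf Case 1.} $\alpha>\frac12$. Then $l=2$ or $l=\infty$. Let $y=(\epsilon,0)$ with $\epsilon$ small. Integrating \eqref{ode}, we find that as $t\to\infty$ the point $S^{it}y$ satisfies $w\sim1/(it)$ and $z=O(|w|^{1/2+\sigma})$. Moreover
\begin{equation}\label{det}
|\det dS^{it}(y)|\approx t^{-2-\alpha}.
\end{equation}

Suppose that $l=\infty$. By \eqref{omega}, $\re w\ge(2\epsilon)^{-1}t^{-2}$ at $S^{it}y$ for large $t$. Since $\varphi=O(|w||z|^2)$ up to terms of high order, $\Omega$ contains the polydisc about $S^{it}y$ with radii $t^{-2}$ and $t^{-1/2}$. The Cauchy estimates for $S^{-it}$ give $|\det dS^{it}(y)|\ge c't^{-5/2}$. This contradicts \eqref{det}.

So $l=2$. If $c<0$, then the maps $S^{-it}$ extend, with a uniform bound, to a fixed neighborhood of $p$, by Lewy's theorem. This again contradicts \eqref{det}. So $p$ is a strongly pseudoconvex orbit accumulation point, and $\Omega$ is biholomorphic to $E_1$ by the Wong--Rosay theorem \cite{R}.

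\medskip\noindent{\bf Case 2.} $\alpha\le\frac12$. Now $\theta=\alpha$. Put $\xi=zw^{-a}$. For small $\epsilon_R$, the set
$$
D_R=\{|\xi|<R,\ |w|<\epsilon_R,\ |\arg w|<\pi/4\}
$$
lies in $\Omega$, because $\varphi=o(|w|)$ there. The errors in \eqref{ode} and \eqref{omega} are integrable along the orbits from $D_R$. Hence the limit
$$
\Phi=\lim(\omega-\zeta,\xi)\circ S^\zeta\qquad(\zeta\to\infty,\ \re\zeta\ge0)
$$
exists on $D_R$. It satisfies $\Phi=(\omega,\xi)+O(|w|^\sigma)$ and $\Phi\circ S^\zeta=\Phi+(\zeta,0)$.

Use the last relation to extend $\Phi$ to the open set $B\subset\Omega$ of points whose forward real orbit enters some $D_R$. This set is invariant under all $S^\zeta$. Far out in $D_R$, the map $\Phi$ is close to the identity in the coordinates $(\omega,\xi)$. It follows that $\Phi$ is injective and that its second component takes every value. So
$$
\Phi(B)=\{(\omega,\xi)\in\CC^2:\re\omega>\psi(\xi)\}.
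$$
Here $\psi$ is finite, because $\Omega$ contains no entire curve.

We compute $\psi$ by following a boundary orbit to $p$ in both directions. Fix $\xi$. The corresponding orbit, run backward, reaches a point $q\in M$. Then $\Phi(S^sq)=(\psi(\xi)+it_0+s,\xi)$ for $s>0$, with $t_0\in\RR$. Equations \eqref{ode} and \eqref{omega} hold up to $M$, so the asymptotics of $S^{s+it}q$ persist down to $s=0$. As $t\to\pm\infty$, the point $S^{it}q\in M$ therefore satisfies
$$
w\sim\frac1{it},\qquad z=|t|^{-a}e^{\mp i\pi a/2}(\xi+o(1)),\qquad t^2\re w\to\psi(\xi)+c_\pm ,
$$
where the constants $c_\pm$ depend only on $\kappa$. At this point $\re w=\varphi$.

Let $\varphi_*$ be the part of $\varphi$ of lowest weight $d$. If all its terms have weight $>2$, put $\varphi_*=0$ and $d=2$. As $\varphi$ is divisible by $z\bar z$, we have $\varphi_*=P_0(z)+(\im w)P_1(z)$, where $P_0$ and $P_1$ are homogeneous of degrees $d/\alpha$ and $(d-1)/\alpha$. Let $|t|\to\infty$ through values with $|t|^{i\im a}=1$. Then
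$$
t^2\varphi=|t|^{2-d}\Big((P_0\mp P_1)(e^{\mp i\pi a/2}\xi)+o(1)\Big).
$$
The left side is bounded for every $\xi$, so $d=2$. Thus
$$
\psi(\xi)+c_\pm=(P_0\mp P_1)(e^{\mp i\pi a/2}\xi).
$$
Comparing the two signs gives $P_1(e^{i\pi a}z)=-P_1(z)$. A monomial $z^m\bar z^n$ of $P_1$ has $m,n\ge1$ and $\alpha(m+n)=1$. So $|\alpha(m-n)|<1$, and the monomial cannot change sign under $z\mapsto e^{i\pi a}z$. Hence $P_1=0$.

If $l=\infty$, then $P_0=0$ and $\psi$ is constant. If $l=2k$, then $\psi=c|\xi|^{2k}+\text{const}$. Since $B$ contains no entire curve, we conclude that $l=2k$ and $c>0$. A Cayley transform now identifies $B$ with $E_k$.

It remains to show that $B=\Omega$. We have seen that
$$
\varphi=c|z|^{2k}+O\big(|z|^{2k+1}+|w||z|^{k+1}+|w|^2\big).
$$
So on $\Ob$ near $p$,
\begin{equation}\label{peak}
\re(1/w)+C\ge\tfrac c2\,|z|^{2k}/|w|^2 .
\end{equation}
As $t\to\infty$, the maps $S^{it}$ tend to $p$ on $D_R$, hence locally uniformly on $\Omega$. Given $y\in\Omega$, take a relatively compact subdomain containing $y$ and a point of $D_R$. For large $t$, the functions $\re(1/w)\circ S^{it}+C+1$ are positive and pluriharmonic on it. They are bounded at the point of $D_R$, so by Harnack's inequality they are bounded at $y$. By \eqref{peak}, $\xi(S^{it}y)$ is bounded. Equations \eqref{ode} and \eqref{omega} then show that $S^{it}y\in B$ for large $t$. Hence $y\in B$, and $\Omega$ is biholomorphic to $E_k$.

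\medskip
Finally we consider the other boundary points. In both cases $p$ is of type $2k$ with $c>0$, and $S^{it}\to p$ on $\Omega$ as $t\to\infty$. On $\Ob$ near $p$ we have $|z|^{2k}\le C|w|$. By the weights in Case 1 of Lemma \ref{form}, $X_1=-w^2(1+o(1))$ there. So $p$ is an isolated zero of $X$ in $\Ob$. The set $S^s(\Ob)$ is connected, contains $p$, and lies in $\{|X|\le C/s\}$. It therefore shrinks to $p$ as $s\to\infty$, and $p$ is the only zero.

Let $q\in M\setminus\{p\}$. If $S^sq\in M$ for all $s$, then $\zeta\mapsto S^\zeta q$ provides nonconstant discs in $M$ arbitrarily close to $p$. This is impossible, because finite type is an open condition. So $S^sq\in\Omega$ for some $s$, and $S^s(S^{it}q)=S^{it}(S^sq)\to p$. Since $S^s$ is a continuous injection of the compact set $\Ob$ fixing $p$, it follows that $S^{it}q\to p$. Thus $S^{it}q$ is of finite type for large $t$. The map $S^{it}$ is a smooth CR diffeomorphism of $M$, so $q$ is of finite type as well.

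This proves Theorem \ref{T3}, and with it Theorem \ref{T0}. \hfill$\Box$

\end{document}
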